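\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\F{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\E{{\mathbf E}}
\newcommand\one{{\mathbf 1}}
\newcommand\calF{{\mathcal F}}
\newcommand\calC{{\mathcal C}}
\newcommand\OO{{\mathcal O}}
\newcommand\height{{\mathrm h}}
\newcommand\gr{{\mathfrak g}}
\newcommand\eps\varepsilon
\newcommand\ph\varphi
\newcommand\xns{X_{\mathrm{ns}}^+(p)}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\PSL{{\mathrm{PSL}}}

\title{Rational points on $X_{\mathrm{ns}}^+(p)$: at most one exception}
\author{Claude}
\date{Autonomous unpublished manuscript}

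\begin{document}
\maketitle

\begin{abstract}
We prove that for every sufficiently large prime $p$ the non-split Cartan
curve $\xns$ has at most one rational point without complex multiplication.
Hence at most one non-CM $j$-invariant in $\Q$ has a non-surjective Galois
representation modulo $p$. The proof is unconditional. It combines isogeny
bounds and the theorem of Gross, Zagier, Kolyvagin and Logachev with a
Hecke-twisted form of Vojta's inequality on $X(p)\times X(p)$.

\medskip
AMS 2020 Mathematics Subject Classification 11G18 (primary), 11G05, 11F72,
14G40 (secondary).
\end{abstract}

\section{Introduction}

For a prime $p$, let $\xns$ be the modular curve attached to the normalizer of
a non-split Cartan subgroup of $\mathrm{GL}_2(\F_p)$. A point of this curve is
called \textsl{trivial} if it is a cusp or a CM point. Serre~\cite{Se72} asked
whether the representation $\rho_{E,p}$ on the $p$-torsion of a non-CM elliptic
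curve $E/\Q$ is surjective for all $p$ beyond an absolute bound. After the work
of Mazur~\cite{Ma78}, Serre~\cite{Se81}, Bilu and Parent~\cite{BP11}, and Bilu,
Parent and Rebolledo~\cite{BPR}, this amounts to asking whether $\xns(\Q)$ is
trivial for large $p$.

The methods of \cite{BP11,BPR} need a quotient of the Jacobian of rank zero and
two Galois orbits of cusps. Neither is available here. The set $\xns(\Q)$ has
been determined for a few primes, such as $13$, $17$ and $23$, by quadratic
Chabauty \cite{BDMTV1,BDMTV2,HLLMP}. For general $p$, Dogra and Le
Fourn~\cite{DLF} bounded its cardinality by a polynomial in $p$. We prove the
following.

\begin{theorem}\label{MT}
There is an absolute constant $p_0$ such that, for every prime $p>p_0$, the
curve $\xns$ has at most one non-trivial rational point. In particular
$\#\xns(\Q)\le14$.
\end{theorem}

\begin{corollary}\label{serre}
For every sufficiently large prime $p$, the representation $\rho_{E,p}$ is
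surjective for all non-CM elliptic curves $E/\Q$, with the possible exception
of a single $j$-invariant.
\end{corollary}

We do not eliminate the possible exception, so this does not answer Serre's
question. It is the analogue for that question of the theorem of Heilbronn and
Linfoot on the tenth imaginary quadratic field of class number one.

The argument also applies to points of bounded degree. Call two points
\textsl{isogenous} if their elliptic curves are isogenous over $\bar\Q$. Call a
non-trivial point \textsl{plain} if it is not isogenous to any Galois conjugate
other than itself. Non-trivial rational points are plain.

\begin{theorem}\label{MTd}
Let $d\ge1$, and let $p$ be a prime which is large enough in terms of $d$. If
$P,Q\in\xns(\bar\Q)$ are plain points of degree at most $d$, then $Q$ is
isogenous to a conjugate of $P$.
\end{theorem}

Turcas~\cite{Tu26} has recently deduced a positive answer to Serre's question
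from the Bombieri--Lang conjecture. He reports \cite[\S1.4]{Tu26} that on
7~December 2026 Alp\"oge announced proofs of Vojta's conjecture and of an
explicit form of Serre's uniformity over all number fields. Those statements
would imply ours. According to the same report they were released without
proofs, and nothing below depends on them.

Here is the idea. Two rational points $P$ and $Q$ have proportional components
at every newform of analytic rank one. One therefore expects a Hecke operator
$Z$ for which the N\'eron--Tate pairing $\langle P,ZQ\rangle$ is nearly as
large as possible. Vojta's method~\cite{Vo91} forbids this when the heights of
$P$ and $Q$ exceed some threshold. The isogeny theorem only guarantees heights
$\gg p$, and the whole difficulty is to bring the threshold below $p$. We do so
by working on $X(p)\times X(p)$. There the pair $(P,Q)$ gives about $p^4$
points, which carry on average a fraction $1/p$ of the pairing. A point
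contributes to the final inequality through the cube of this fraction, so that
a factor $p$ remains.

Several ingredients are adapted from earlier work. Comparing heights under many
endomorphisms with the Mordell--Weil rank goes back to Demjanenko and Manin.
Parent~\cite{Pa18} used Arakelov theory and Mumford's inequality on the square
of $X_0(p)$, together with quotients of rank zero. The argument by commutation
and gonality in Proposition~\ref{hecke} is modelled on that of Kenku and
Momose~\cite{KM} for automorphisms; see also Clozel and Ullmo~\cite{CU}. The
first moment of $L'(f,1)$ in Section~\ref{End} was used for $\xns$
in~\cite{DLF}.

\paragraph{Plan of the article}
Section~\ref{Heights} compares N\'eron--Tate heights with the height of the
$j$-invariant. Section~\ref{Vojta} bounds $\langle P,ZQ\rangle$ when $Z$ has
small intersection numbers with all Hecke correspondences. In
Section~\ref{Choice} we construct enough such operators, and
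Section~\ref{End} completes the proofs.

\paragraph{Convention}
The prime $p$ is large, and $\eps>0$ is arbitrarily small and may change from
line to line. We fix a small absolute constant $\delta>0$. Implied constants
depend only on $\eps$ and $d$; in an exponent $O(\delta)$ they are absolute.
Indices $m,n$ of Hecke operators are prime to $p$. Sums over places are
weighted so that heights are absolute. Adelic line bundles are meant in the
sense of Zhang~\cite{Zh95}, with rational coefficients allowed.

\section{Heights on modular curves}\label{Heights}

\subsection{Notation}

Put $G=\mathrm{PGL}_2(\F_p)$. Let $N\subset G$ be the normalizer of a non-split
Cartan subgroup, of order $2(p+1)$, and let $T$ be the diagonal torus. Let
$X/\Q$ be the complete modular curve classifying elliptic curves with a basis
of the $p$-torsion given up to scalars. The group $G$ acts on $X$ over $\Q$,
and
$$Y:=X/N=\xns,\qquad X/T\simeq X_0(p^2).$$
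The curve $X$ has two geometric components, which are Galois conjugate. Each is
the usual curve $X(p)$. We write $J=\mathrm{Pic}^0(X)$.

Let $C_n$ be the correspondence given by cyclic $n$-isogenies, of degree
$\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$. It commutes with $G$, and
$T_n=\sum_{k^2\mid n}C_{n/k^2}$. The product $C_mC_n$ is a non-negative
combination of the $C_k$ with $k\mid mn$, in which $C_1$ has coefficient
$\delta_{mn}\psi(n)$.

Let $\calF$ be the set of newforms of weight $2$, trivial character and level
$p$ or $p^2$. We regard the eigenvalues $t_n$ of $C_n$ and
$a_n=\sqrt n\,\lambda_n$ of $T_n$ as functions on $\calF$; recall that
$\lambda_n\ll n^\eps$. One has $H^0(X,\Omega^1)=\bigoplus_{f\in\calF}\pi_f$,
where $\pi_f$ is an irreducible representation of $G$ of dimension
$d_f\in\{p-1,p,p+1\}$. Its normalized character
$\chi_g(f)=\mathrm{tr}\,\pi_f(g)/d_f$ is real, and $|\chi_g|\le2/(p-1)$ for
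$g\ne1$.

Let $\calF^+$ be the set of newforms of level $p^2$ fixed by $w_{p^2}$. By
Chen's isogeny \cite{Ch98,dSE}, the space $\pi_f^N$ is a line if $f\in\calF^+$
and is zero otherwise. Thus $\#\calF^+$ is the genus $g_Y\sim p^2/24$ of $Y$.
For a real function $\ph$ on $\calF$ we put
$$\E\ph=\frac1{g_Y}\sum_{f\in\calF}\ph(f),\qquad \|\ph\|^2=\E\ph^2 .$$
Functions on $\calF^+$ are extended by zero, and $\one$ is the indicator of
$\calF^+$. The real Hecke algebra is $\R^\calF$. So a function $z$ on $\calF$
defines a self-adjoint operator $Z\in\mathrm{End}(J)\otimes\R$, commuting with
$G$ and with Galois.

\subsection{Green functions}

Let $C$ be $Y$ or a component of $X$, and let $D_C$ be the degree of
$j:C\to\PP^1$. Put $\xi=D_C^{-1}j^*\OO(1)$, where $\OO(1)$ has its canonical
metric. This bundle is nef, of degree $1$, and $\xi^2=0$. Its height function
is $\height/D_C$, where $\height(x)$ is the Weil height of $j(x)$. We map $C$
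to $\mathrm{Pic}^0(C)\otimes\Q$ by $x\mapsto x-\xi$, and omit this map from the
notation. Cusps go to $0$ by the Manin--Drinfeld theorem.

Let $\mu_v$ be the curvature of $\xi$ at a place $v$, and $\gr_v$ its Green
function, normalized by $\int\gr_v(x,\cdot)\,d\mu_v=0$. The Faltings--Hriljac
formula fixes our normalization of the N\'eron--Tate pairing:
\begin{equation}\label{FH}
\sum_v\gr_v(x,y)=\frac{\height(x)+\height(y)}{D_C}-\langle x,y\rangle
\qquad(x\ne y).
\end{equation}
Points on different components of $X$ are orthogonal. We write
$\langle x,y\rangle=\sum_f\langle x,y\rangle_f$ for the decomposition under the
Hecke algebra, and $|x|_f^2=\langle x,x\rangle_f$. If $\tilde P,\tilde Q\in X$
lie above $P,Q\in Y$, then
\begin{equation}\label{lift}
\langle P,ZQ\rangle=\sum_{g\in N}\langle\tilde P,Zg\tilde Q\rangle .
\end{equation}
The sum of $\gr_v(x,\cdot)$ over a fibre of $j$ is the Green function
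$\gr^0_v(j,j')=\log^+|j|_v+\log^+|j'|_v-\log|j-j'|_v$ of the $j$-line.

Our curves have good reduction outside $p$. At $p$ we use the semistable model
of Edixhoven and Parent \cite[\S2]{EP}, divided by the group of their auxiliary
level structure, which can be taken of bounded order. The resulting graph of
$X(p)$ has $p+1$ Igusa vertices. They lie above the Gauss point and are
permuted transitively by $\PSL_2(\F_p)$. Each is joined to each of the
remaining (Drinfeld) vertices by an edge of length $O(p^{-2})$, where $v(p)=1$.
The stabilizer of an edge in $N$ has order at most $2$. So the graphs of $X(p)$
and of $Y$ both have diameter $O(p^{-2})$.

\begin{lemma}\label{green}
We have $\gr_v\ge0$ for $v\nmid p\infty$, and $\gr_v\ge-O(D_C^{-1}\log p)$ for
$v\mid\infty$. For $v\mid p$ we have $\gr_v\ge-O(p^{-2}\log p)$, and
$|\gr_v(x,y)|\ll p^{-2}\log p$ if $y$ lies on the graph.
\end{lemma}

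\begin{proof}
The statements at finite places follow from the description above. At infinity,
the minimum principle reduces us to $|j(x)|=|j(y)|=1$. There $\gr_v$ differs by
$O(1/D_C)$ from the hyperbolic Green function, because both measures are pulled
back from the $j$-line. The latter function is
$2\pi\int_0^\infty(K_t(x,y)-V^{-1})\,dt$, where $K_t$ is the heat kernel and
$V\asymp D_C$ is the area. Comparison with level one gives
$K_1(x,x),K_1(y,y)\ll1$. Selberg's bound then gives
$K_t(x,y)-V^{-1}\ll e^{-3t/16}$ for $t\ge1$. Use this for $t\ge20\log p$, and
$K_t\ge0$ for smaller $t$.
\end{proof}

With \eqref{FH} this gives a form of Mumford's inequality:
\begin{equation}\label{mumford}
\langle x,y\rangle\le O\bigl(p^{-2}(\height(x)+\height(y)+\log p)\bigr)
\qquad(x\ne y\text{ in }Y(\bar\Q)).
\end{equation}

\subsection{Comparison of heights}

The isogeny bounds of Gaudron and R\'emond~\cite{GR}, in the form given by Le
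Fourn \cite[Theorem~5.2]{LF}, show that
\begin{equation}\label{isog}
\height(P)\gg p\quad\text{for every non-trivial $P\in Y(\bar\Q)$ of degree at
most $d$.}
\end{equation}
We also use that $p^{-\eps}\ll L(1,\mathrm{Sym}^2f)\ll p^\eps$ for $f\in\calF$,
the lower bound being due to Hoffstein and Lockhart~\cite{HL}.

Let $L_f$ on $X$ and $L_Y$ on $Y$ be the nef adelic bundles, pulled back from
the Jacobians, whose heights are $|x|_f^2$ and $|x|^2$. (The first has real
coefficients.) Let $\rho$ be the measure on the $j$-line which, on the standard
fundamental domain, is $e^{-\mathrm{Im}\,\tau/p}$ times the hyperbolic measure.
Its pull-backs are also denoted by $\rho$.

\begin{lemma}\label{density}
At infinity, $c_1(L_f)\ll p^{-2+\eps}\rho$ and $c_1(L_Y)\ll\rho$.
\end{lemma}

\begin{proof}
Put $s=\mathrm{Im}\,\tau\ge\sqrt3/2$. Up to a constant, the hyperbolic
densities of these measures are $s^2\sum|F(\tau)|^2$, where $F$ runs over an
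orthonormal basis of $\pi_f$, respectively of $H^0(Y,\Omega^1)$.

Every cusp of $Y$ has width $p$. At each cusp, the strip of width $p$ above
$s=1/2$ maps to $Y$ with bounded multiplicity. For $F$ of norm $1$, the mean
value inequality gives $s^2|F|^2\ll1$ for $s\le p$. The Schwarz lemma in
$e^{2\pi i\tau/p}$ gives the decay for $s\ge p$.

The first measure is $G$-invariant, so one fundamental domain suffices. Take a
basis of eigenvectors for $\tau\mapsto\tau+1$. The $T$-fixed vector
$\sum_{p\nmid n}a_n(f)e^{2\pi in\tau/p}d\tau$ has squared norm
$\gg p^{5-\eps}$ on $X$. Its $p-1$ eigencomponents are the partial sums over
the non-zero classes of $n$ modulo $p$. They are permuted by $T$, so each has
squared norm $\gg p^{4-\eps}$. By Cauchy's inequality they contribute
$$\ll p^{-4+\eps}s^2\sum_n|a_n(f)|^2e^{-2\pi ns/p}\ll p^{-2+\eps}e^{-s/p}.$$
At most two basis vectors remain. They are multiples of newforms on
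$\Gamma_1(p)$ which are twists of $f$. Such a newform has squared norm
$\gg p^{3-\eps}$ on $X(p)$, so it contributes less.
\end{proof}

\begin{proposition}\label{compare}
\begin{enumerate}
\item For $f\in\calF$ and $x\in X(\bar\Q)$ we have
$|x|_f^2=2d_f\height(x)/|G|+O(p^{-2+\eps})$.
\item For $P$ as in \eqref{isog} we have
$\height(P)/\log p\ll|P|^2\ll\height(P)\log p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be $L_f$ or $L_Y$, and let $A\in\mathrm{Pic}^0(C)\otimes\R$ be the
class of $L-(\deg L)\xi$. The metric on this bundle differs from a flat one by
the potentials $U_v(x)=\int\gr_v(x,\cdot)\,c_1(L)_v$. Evaluating at a cusp to
determine the constant, we get
$$\height_L(x)=\frac{\deg L}{D_C}\height(x)-\langle x,A\rangle
+O\Bigl(\sum_v\sup|U_v|\Bigr).$$
We have $U_v=0$ for $v\nmid p\infty$. At infinity,
$\int\gr_v(x,\cdot)\,d\rho=\int\gr_v^0(j(x),\cdot)\,d\rho\ll\log p$. By
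Lemma~\ref{green}, a bound $c_1(L)\le\kappa\rho$ therefore implies
$|U_v|\ll\kappa\log p$.

The bundle $L_f$ has degree $d_f$ on each component. Also $A=0$, since
$\PSL_2(\F_p)$ fixes $A$ and the quotient curve has genus $0$. For $v\mid p$,
the function $U_v$ is invariant, and its flux across any level set on the graph
is $O(p)$. Every edge has at least $p+1$ translates, so the slopes of $U_v$ are
$O(1)$. Hence $|U_v|\ll p^{-2}\log p$, which proves the first item.

For $L_Y$ we have $|U_v|\ll\log p$ at $p$ by Lemma~\ref{green}. The class of
$L_Y$ is $K_Y+2\xi$. Thus $A=-R$, where $R=\sum c_ee$ is summed over the $O(p)$
elliptic points, with $c_e\in\{1/2,2/3\}$. So
\begin{equation}\label{hY}
|x|^2=(2g_Y/D_Y)\,\height(x)+\langle x,R\rangle+O(\log p).
\end{equation}
Applying this to the elliptic points gives
$\sum c_e|e|^2=|R|^2+O(p\log p)$. By \eqref{mumford},
$|R|^2\le\frac23\sum c_e|e|^2+O(\log p)$. Hence $|R|^2\ll p\log p$. The second
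item now follows from \eqref{isog}, \eqref{hY} and
$|\langle P,R\rangle|\le|P||R|$.
\end{proof}

\section{An upper bound for $\langle P,ZQ\rangle$}\label{Vojta}

In this section and the next, $P$ and $Q$ are plain points of $Y$ of degree at
most $d$, which are \textsl{either equal or non-isogenous}. We assume
$\height(P)\ge\height(Q)$ and put
$$r=\sqrt{\height(P)/\height(Q)},\qquad H=\sqrt{\height(P)\height(Q)},\qquad
\gamma_{PQ}(f)=g_Y\langle P,Q\rangle_f/H .$$
The function $\gamma_{PQ}$ is supported on $\calF^+$, and
$\E(z\gamma_{PQ})=\langle P,ZQ\rangle/H$. Define
$$\Lambda(z)=\sup_{n,\ g\in G}\ \frac1n
\Bigl|\sum_{f\in\calF}z(f)\,d_f\,\chi_g(f)\,a_n(f)\Bigr| .$$
This section is devoted to the following inequality.

\begin{theorem}\label{vojta}
Let $\|z\|\le1$. Assume that $\Lambda(z)\le p^{2-\delta}$ if
$r\le p^{\delta/2}$, and that $\Lambda(z)\le p^{2+\delta/8}$ if
$r>p^{\delta/2}$. Then $\E(z\gamma_{PQ})\ll p^{-\delta/8+\eps}$.
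\end{theorem}

By continuity we may assume that $Z$ is rational. We also write $Z$ for the
pull-back to $X\times X$ of the canonically metrized Poincar\'e bundle whose
height is $\langle x,Zy\rangle$. Let $\xi_1,\xi_2$ be the pull-backs of $\xi$.
For positive rationals $a,b$ put
$$D=a\xi_1+b\xi_2-Z .$$
Choose lifts $\tilde P,\tilde Q$, equal if $P=Q$, and let
$$\Sigma_0=\{(g\tilde P,gg'\tilde Q):g\in G,\ g'\in N\},$$
omitting $g'=1$ if $P=Q$. This set depends only on $(P,Q)$. Its distinct Galois
conjugates are disjoint, since $P$ and $Q$ are plain. Let $\Sigma$ be their
union. It has $O(p^4)$ points and lies on $O(p^3)$ fibres of the first
projection. Any fibre of either projection contains $O(p)$ of its points.

\subsection{Curves of small degree}

Call a reduced curve $W\subset X\times X$ \textsl{invariant} if it is defined
over $\Q$, is stable under the diagonal action of $G$, and has no component
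contained in a fibre. Let $d_1,d_2$ be the degrees of its projections.

\begin{proposition}\label{hecke}
There is an absolute $c>0$ such that every invariant curve with
$d_1,d_2<cp^3$ is a union of correspondences $gC_n$, with $g\in G$ and
$p\nmid n$.
\end{proposition}

\begin{proof}
By the Eichler--Shimura relation, $C_2$ acts on the $3$-adic Tate module of $J$
as $\mathrm{Frob}_2+2\,\mathrm{Frob}_2^{-1}$. It therefore commutes with every
endomorphism defined over $\Q$, and $W'=W\circ C_2-C_2\circ W$ acts as zero on
$J$. For $x,x'$ on the same component, $W'(x)-W'(x')$ is then the divisor of a
function of degree at most $6d_1$. The gonality of $X(p)$ is $\gg p^3$
\cite{Ab96}. So for small $c$ the divisor $W'(x)$ is locally independent of
$x$. As $W'$ has no fibral component, $W'=0$.

Call a non-cuspidal point $x$ good if every branch of $W$ above $x$ is the
graph of a holomorphic germ with non-cuspidal values. All but finitely many
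points are good. Since $C_2$ is \'etale away from the cusps, the identity
$W\circ C_2=C_2\circ W$ shows that $C_2$ takes good points to good points. But
$C_2$ is symmetric and its non-cuspidal orbits are infinite. Hence every
non-cuspidal point is good. The same holds for the transpose of $W$. Away from
the cusps, the normalization of $W$ is thus finite \'etale over both factors.
Each component therefore comes from an element of the commensurator
$\mathrm{PGL}_2^+(\Q)$, and parametrizes pairs $(E,E')$ linked by a cyclic
isogeny of some degree $n$.

If $p\nmid n$ we obtain a component of some $gC_n$. Suppose that $p\mid n$. For
generic $x$, the points of $W(x)$ correspond to pairs $(E',\iota)$, where
$\iota:\PP(E[p])\to\PP(E'[p])$ is a projective isomorphism. By $G$-invariance
this set of pairs depends only on $E$, so it is stable under the monodromy
group $\SL_2(\Z)$. The stabilizer $\Gamma_0(n)$ of $E'$ acts on the two
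projective lines through the group of all pairs
$$\begin{pmatrix}u&*\\0&u^{-1}\end{pmatrix},\quad
\begin{pmatrix}u&0\\ {*}&u^{-1}\end{pmatrix},$$
which has order $p^2(p-1)/2$. The subgroup compatible with $\iota$ injects into
the first factor. If it contains an element of order $p$, then $\iota$ matches
the two fixed points, which forces $u^4=1$. In all cases its order is at most
$2p$. So $d_1\ge(p+1)p(p-1)/4$, a contradiction.
\end{proof}

\subsection{Ampleness and jets}

Let $\alpha\le\beta$ be positive rationals. Below, $k$ is a large and
sufficiently divisible integer, and $u_1,u_2$ are local parameters on the two
factors at a point of $\Sigma$.

\begin{proposition}\label{ample}
There is a constant $c_1$, depending only on $d$, with the following property.
Assume that $\|z\|\le1$, $ab\ge c_1p^3$, $a+b\ge c_1\Lambda(z)$, and that
\begin{equation}\label{alt}
\min(a,b)\ge c_1\beta p^2\qquad\text{or}\qquad
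a\ge c_1\alpha p^3,\ \ b\ge c_1\beta p .
\end{equation}
Then the underlying bundle of $D$ is ample, and $H^0(kD)$ surjects onto the
direct sum over $\Sigma$ of the spaces of jets modulo
$(u_1^{k\alpha/2},u_2^{k\beta/2})$.
\end{proposition}

\begin{proof}
For a curve $W$, let $e(W)$ be the sum of
$\min(\alpha\,\mathrm{ord}\,u_1,\beta\,\mathrm{ord}\,u_2)$ over its branches at
the points of $\Sigma$. We claim that on each component of $X\times X$
\begin{equation}\label{claim}
|Z\cdot W|+2e(W)\le\tfrac12(a\xi_1+b\xi_2)\cdot W .
\end{equation}
For fibres this follows from \eqref{alt}. Any other irreducible curve may be
replaced by its orbit under $G$ and Galois. So let $W$ be invariant, with
degrees $d_1,d_2$ on the component considered. The right side of \eqref{claim}
is $(ad_1+bd_2)/2$. If $m_x$ is the multiplicity of $W$ at $x$, we have
$$e(W)\ll\alpha p^3d_1,\qquad e(W)\le\beta\sum_{x\in\Sigma}m_x .$$
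It therefore suffices to prove
\begin{equation}\label{claim2}
|Z\cdot W|\ll(p^3d_1d_2)^{1/2}+\Lambda(z)\min(d_1,d_2),\qquad
\sum_{x\in\Sigma}m_x\ll p^2(d_1+d_2).
\end{equation}

Suppose first that $\max(d_1,d_2)\ge cp^3$. Put $W_0=W-d_2\xi_1-d_1\xi_2$. By
the Hodge index theorem $W_0^2\le0$ and $(Z\cdot W)^2\le Z^2W_0^2$. Moreover
$-Z^2\le2\sum z(f)^2d_f\ll p^3$. Let $g_X\ll p^3$ be the genus of $X(p)$.
Adjunction, and the Hurwitz formula for the projection of larger degree, give
$$-W_0^2+\sum_xm_x(m_x-1)\le2d_1d_2+(2g_X-2)\min(d_1,d_2)\ll d_1d_2 .$$
This proves the first bound in \eqref{claim2}. Cauchy's inequality gives
$\sum_\Sigma m_x\ll p^4+p^2(d_1d_2)^{1/2}$, which proves the second.

Otherwise $W$ is a union of curves $gC_n$, and $d_1=d_2$. The intersection
number of $Z$ with $gC_n$ is $2\sum z(f)d_f\chi_g(f)t_n(f)\ll\Lambda(z)n$, so
$Z\cdot W\ll\Lambda(z)d_1$. If $W$ meets $\Sigma$, then $P=Q$ and $W$ contains
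the graphs of all elements of a non-trivial conjugacy class. Hence
$d_1\gg p^2$. Since $W$ is smooth at non-trivial points,
$\sum_\Sigma m_x\ll p^4\ll p^2d_1$. This proves \eqref{claim}.

In particular $D-\frac12(a\xi_1+b\xi_2)$ is nef, so $D$ is ample. Fix a
sufficiently divisible $k_0$. Blow up the ideal $\mathcal I$ which equals
$(u_1^{k_0\alpha},u_2^{k_0\beta})$ at each point of $\Sigma$, and let
$\mathcal E$ be the exceptional divisor. By \eqref{claim}, $k_0D-2\mathcal E$
is nef. Hence $k_0D-\mathcal E$ is ample, and Serre vanishing gives
$H^1(kD\otimes\mathcal I^{k/k_0})=0$. Finally
$\mathcal I^{k/k_0}\subset(u_1^{k\alpha/2},u_2^{k\beta/2})$.
\end{proof}

\subsection{The arithmetic volume}

We work on one component of $X\times X$, over a large number field. Let
$\hat\chi(D)$ be the lower limit of $k^{-3}$ times the arithmetic Euler
characteristic of $H^0(kD)$ with its supremum norms. We shall use Yuan's
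inequality \cite[Theorem~2.2]{Yu08}:
\begin{equation}\label{yuan}
6\hat\chi(A-B)\ge A^3-3A^2B .
\end{equation}
It is stated for ample hermitian bundles, and extends to nef adelic bundles by
approximation. The metric of $D$ need not be semipositive, but it is so along
fibres, and this is enough.

\begin{lemma}\label{HS}
If the underlying bundle of $D$ is ample, then $6\hat\chi(D)\ge D^3$.
\end{lemma}

\begin{proof}
For a small rational $s>0$, let $M_s$ be the nef bundle of height
$\frac12|sx-s^{-1}Zy|^2$. Then $M_s=\frac12s^2L-Z+L'$, where $L=\sum L_f$ comes
from the first factor and $L'$ is nef and comes from the second. Put
$$D_s=(a-\tfrac12s^2\deg L)\,\xi_1+b\xi_2+M_s-L' .$$
We have seen that $L-(\deg L)\xi$ has trivial class. So $D_s$ and $D$ have the
same underlying bundle. As $s\to0$ the metrics converge uniformly and
$D_s^3\to D^3$. It thus suffices to treat $D_s$. We may also replace the last
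term $L'$ by a uniformly close semipositive hermitian bundle $L''$ on a
projective model of the curve. Call the result $D'$.

Extend the number field $K$ so that there is an elliptic curve with good
reduction everywhere whose quotient by $\pm1$ is $\PP^1_{\OO_K}$. Let $B_0$ be
$\OO(1)$ with the resulting canonical (Latt\`es) metric. It is nef, $B_0^2=0$,
and it is given by the model $\OO(1)$ at finite places. At infinity its
curvature dominates a positive multiple of the Fubini--Study form. By
\cite{CMPT} our model admits a finite morphism $\phi$ to $\PP^1_{\OO_K}$.
Replace the archimedean potentials of $L''$ by harmonic ones on tiny discs, and
smooth them. We may then assume that its curvature vanishes near the critical
points of $\phi$.

If $B$ is a large multiple of $\phi^*B_0$, then $B-L''$ is semipositive and of
positive degree. It becomes nef after adding a constant $c'$. Hence
$A=D'+B+c'$ is nef. Since $AB^2=B^3=0$, inequality \eqref{yuan} reads
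$6\hat\chi(D'+c')\ge(D'+c')^3$. By ampleness and Riemann--Roch, the constant
$c'$ contributes the same amount to both sides.
\end{proof}

\begin{lemma}\label{budget}
Every subspace of $H^0(kD)$ has Euler characteristic at most $o(k^3)$. Under
the hypotheses of Proposition~\ref{ample} we have
$\hat\chi(D)\ge-O((a+b)p^\eps)$.
\end{lemma}

\begin{proof}
If $j(x)$ and $j(y)$ are roots of unity, the sum of $\height_D(x,gy)$ over
$g\in\PSL_2(\F_p)$ is zero. So the points with $\height_D\le0$ are Zariski
dense. By the product formula, every non-zero section $\sigma$ of $kD$
satisfies $\sum_v\log\|\sigma\|_{v,\sup}\ge0$. Minkowski's theorem gives the
first assertion.

The hypotheses of Proposition~\ref{ample} also hold for $-z$. So
$\bar D=a\xi_1+b\xi_2+Z$ is ample too. Lemma~\ref{HS} and the first assertion
give $\bar D^3\le0$. Since $\xi^2=0$,
$$6\hat\chi(D)\ge D^3\ge D^3+\bar D^3=6(a\xi_1+b\xi_2)Z^2 .$$
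By the Faltings--Hriljac formula, the self-intersection of $Z$ on the fibre
above $x$ lies between $-|Zx|^2$ and $0$. Compute $\xi_1Z^2$ with the sections
$j^\ell-1$, for primes $\ell\to\infty$. This shows that it is the limit of the
means of these self-intersections over the points with $j(x)^\ell=1$. For such
points Proposition~\ref{compare} gives
$|Zx|^2=\sum z(f)^2|x|_f^2\ll p^\eps$. The same applies to $\xi_2Z^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{vojta}}

Let $x$ be a coordinate of a point of $\Sigma$. At each place $v$ we choose a
disc $|u|_v<1$ around $x$. At finite places we take the residue disc in a
regular semistable model. At infinity we take
$$u=(j-j(x))/\varrho_v,\qquad
\varrho_v=p^{-1}\min(1,|j(x)|_v,|j(x)-1728|_v).$$
Metrize the cotangent line at $x$ by $\|du\|_v=1$.

The arithmetic degree of this line is at most $O(\height(x))$. Indeed, for the
Green metrics $\|du\|'_v=\lim_{y\to x}|u(y)|_ve^{\gr_v(x,y)}$, the degree is
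$|x|^2-4\height(x)/|G|$ by \eqref{FH}. This is $O(\height(x))$ by
Proposition~\ref{compare}. The two metrics agree outside $p\infty$, and differ
by a bounded factor at $p$. At infinity, Lemma~\ref{green} gives
$\gr_v(x,y)\le\gr^0_v(j(x),j(y))+O(\log p)$. Hence
$\sum_{v\mid\infty}\log\|du\|'_v\le O(\height(x)+\log p)$, and \eqref{isog}
concludes.

Consider now the product of two such discs. At a finite place, a multiple of
$D$ has a frame of constant norm there. At infinity each disc has hyperbolic
diameter $O(1/p)$, by the Schwarz lemma. By Lemma~\ref{density}, the
$f$-component of its Abel--Jacobi image has diameter $O(p^{-2+\eps})$ in the
Hodge norm. So $Z$ has a frame of logarithmic norm
$\ll p^{-4+\eps}\sum|z(f)|\ll p^{-2+\eps}$. Also $\log^+|j|$ varies by $O(1)$
on each disc. Thus $kD$ has a frame whose logarithmic norm varies by at most
$k\eta$, where
$$\eta\ll(a+b)p^{-3}+p^{-2+\eps}.$$

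Assume the hypotheses of Proposition~\ref{ample}. Filter $H^0(X\times X,kD)$ by
imposing, at one point $\mathbf x\in\Sigma$ after another and in lexicographic
order, the vanishing of the coefficients of $u_1^iu_2^{i'}$ with
$i<k\alpha/2$, $i'<k\beta/2$. By Proposition~\ref{ample} every step has
codimension one. By Cauchy's inequalities the corresponding quotient has
arithmetic degree at most
$$k\bigl(\height_D(\mathbf x)+\eta
+O(\alpha\height(P)+\beta\height(Q))\bigr).$$
Euler characteristics are additive along the filtration up to $o(k^3)$. Apply
Lemma~\ref{budget} to the whole space and to the last subspace, on each of the
four components. Letting $k\to\infty$, we obtain
$$\frac{\alpha\beta}4\sum_{\mathbf x\in\Sigma}
\bigl(\height_D(\mathbf x)+\eta+O(\alpha\height(P)+\beta\height(Q))\bigr)
\ge-O((a+b)p^\eps).$$
By \eqref{lift}, the sum of $\height_Z$ over $\Sigma_0$, or over any of its
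conjugates, is $|G|\langle P,ZQ\rangle$ if $P\ne Q$. If $P=Q$ one has to
subtract $|G|\langle\tilde P,Z\tilde P\rangle$, and
$\langle\tilde P,Z\tilde P\rangle\ll\Lambda(z)\height(P)p^{-3}+p^\eps$ by
Proposition~\ref{compare}. In both cases, arguing with $\pm z$, we find
\begin{equation}\label{main}
\langle P,ZQ\rangle\ll\Bigl(\frac a{p^2}+p\alpha\Bigr)\height(P)
+\Bigl(\frac b{p^2}+p\beta\Bigr)\height(Q)
+\frac{(a+b)p^\eps}{\alpha\beta p^3}+p^\eps .
\end{equation}

It remains to choose the parameters, rounding them to rationals. Put
$\theta=p^{-\delta/8}$, $\alpha=\theta/(pr)$ and $\beta=\theta r/p$. Take
$$a=b=c_1p^{2-\delta}\quad\text{if }r\le p^{\delta/2};\qquad
a=c_1\theta p^2/r,\quad b=c_1\theta^3p^2r\quad\text{if }r>p^{\delta/2}.$$
The hypotheses of Proposition~\ref{ample} hold, with the first and the second
alternative of \eqref{alt} respectively. We have $\height(P)=rH$,
$\height(Q)=H/r$, and $H\gg pr$ by \eqref{isog}. So every term on the right of
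\eqref{main} is $O(\theta p^\eps H)$.\qed

\section{The choice of $Z$}\label{Choice}

Put $n_0=p^{2\delta}$. For a function $\ph$ on $\calF^+$ let
$$\hat\ph(n)=\E(\ph t_n),\qquad
\ph^\flat=\one\sum_{n\le n_0}\frac{\hat\ph(n)}{\psi(n)}t_n,\qquad
\ph^\sharp=\ph-\ph^\flat .$$
The aim of this section is the following statement.

\begin{theorem}\label{flat}
We have $\|\gamma_{PP}^\sharp\|\ll p^{-\delta/9}$ and
$\sup|\gamma_{PP}^\flat|\ll p^\eps$. If $P$ and $Q$ are not isogenous, then
$\|\gamma_{PQ}\|\ll p^{-\delta/9}$.
\end{theorem}

We would like to apply Theorem~\ref{vojta} with $z$ proportional to
$\gamma_{PQ}$ or to $\gamma_{PQ}^\sharp$. The values of $z$ outside $\calF^+$
do not affect the pairing, and we shall use them to make $\Lambda(z)$ small.

\subsection{Consequences of positivity}

Let $e_N$ be the average over $N$. For $g\in G$ the operator $e_Nge_N$ acts on
$\pi_f^N$ by a real scalar $s_g(f)$. It sends a non-trivial point of $Y$ to an
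average of points with the same $j$-invariant, and the point itself occurs only
if $g\in N$. Say that $\ph$ is \textsl{of type $(K_0,K)$}, where $K_0,K\ge0$,
if $\hat\ph(1)\le K_0$ and
$$\E(\ph t_ns_g)\le Kp^{-2}\psi(n)\log(2n)\qquad
\text{whenever $n>1$ or $g\notin N$.}$$
These are one-sided bounds. A point $n$-isogenous to $Q$ has height
$O(\height(Q)+\log n)$. So \eqref{mumford} and Proposition~\ref{compare} show
that, up to constant factors,
\begin{equation}\label{types}
\gamma_{PP}\text{ is of type }(\log p,1),\qquad
\gamma_{PQ}\text{ is of type }(rp^{-2},r)\text{ if }P\ne Q .
\end{equation}
By the Lefschetz formula, $\one$ is of type $(1,O(1))$.

\begin{lemma}\label{positive}
Let $\ph$ be of type $(K_0,K)$. For $p\le M\le p^2$ we have
\begin{equation}\label{l1}
\sum_{n\le p}\frac{|\hat\ph(n)|}{\sqrt n}\ll K_0+\frac{K\log p}{\sqrt p},
\qquad
\sum_{n\le M}|\E(\ph a_n)|\ll(K_0+K\log p)\frac{M^{3/2}}p .
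\end{equation}
For $g\ne1$ there is a number $\kappa_g\ll1/p$, depending only on $g$, such
that
\begin{equation}\label{class}
\E(\ph t_n\chi_g)=\kappa_g\hat\ph(n)
+O\bigl(p^{-2}(K\psi(n)\log(2n)+|\hat\ph(n)|)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi(t)$ be the mean $\E$ of the function $f\mapsto\ph(f)f(it)$. Then
$\Phi(t)=\sum_{n,m}\hat\ph(n)e^{-2\pi nm^2t}$. The sum $\Phi^+$ of the positive
terms satisfies
$$\Phi^+(t)\ll K_0t^{-1/2}+K(pt)^{-2}\log p\qquad(p^{-2}\le t\le1).$$
All forms in $\calF^+$ have the same Atkin--Lehner sign, so
$\Phi(t)=-(pt)^{-2}\Phi(1/(p^2t))$. At $t=1/M$ the sum of the absolute values
of the terms is therefore
$$2\Phi^+(t)-\Phi(t)\le2\Phi^+(1/M)+(M/p)^2\Phi^+(M/p^2)
\ll K_0M^{3/2}/p+K(M/p)^2\log p .$$
This gives the second bound in \eqref{l1}. For the first, take $M=p$ and use
$\sum_me^{-2\pi nm^2/p}\gg\sqrt{p/n}$ for $n\le p$.

Let $\calC$ be the conjugacy class of $g$, so that $|\calC|\ge p(p-1)/2$. Then
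$\chi_g$ is the mean of $s_{g'}$ over $g'\in\calC$. Put
$\kappa_g=|\calC\cap N|/|\calC|$. The numbers $\E(\ph t_ns_{g'})$, for
$g'\in G/N$, have sum zero. So the sum of their absolute values is
$\ll K\psi(n)\log(2n)+|\hat\ph(n)|$. It remains to see that a coset
$g'N\ne N$ contains at most four elements of $\calC$. The coset is a union of
two projective lines of matrices, on which $\det$ is anisotropic. The class
satisfies an equation $\mathrm{tr}^2=\kappa\det$. This can hold identically on
such a line only if the trace vanishes on it, and then the line is contained in
$N$.
\end{proof}

\begin{lemma}\label{trace}
For $1<n<p$ we have $\hat\one(n)\ll\psi(n)/p$.
\end{lemma}

\begin{proof}
Let $i(g)\ge0$ be the intersection number of $gC_n$ with the diagonal of $X$.
It is a class function, and $\sum_gi(g)=2\psi(n)|G|$ by projection to level
one. Hence $i(g)\ll p\psi(n)$ for $g\ne1$. A cyclic endomorphism of degree $n$
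is not a scalar modulo $p$, since its discriminant is non-zero and at most $4n$
in absolute value. So only the $p^2-1$ cusps contribute to $i(1)$. The branches
of $C_n$ there have the form $q_2^{e}=\zeta q_1^{e'}$, so each cusp contributes
at most $\psi(n)$. Now average the Lefschetz formula over $g\in N$.
\end{proof}

\begin{corollary}\label{sharp}
If $\ph$ is of type $(p^\delta,p^\delta)$, then $u=\ph^\sharp$ satisfies
\begin{equation}\label{good}
\sum_{m\le p^{9/8}}|\E(ua_m)|\ll p^{11/16+O(\delta)},\qquad
\E(ua_n)\ll p^{-1+O(\delta)},\qquad
\E(ua_n\chi_g)\ll p^{-2+O(\delta)}
\end{equation}
for all $n\le n_0$ and $g\ne1$.
\end{corollary}

\begin{proof}
By \eqref{l1} the coefficients of $\ph^\flat$ are $\ll p^{O(\delta)}$. Expand
products by the Hecke relations. The first bound follows from \eqref{l1} for
$\ph$ and for $\one$. Lemma~\ref{trace} gives
$\E(\one t_mt_n)=\delta_{mn}\psi(n)+O(p^{-1+O(\delta)})$ for $m,n\le n_0$, and
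hence the second bound. Finally, \eqref{class} for $\ph$ and for $\one$ gives
$\E(ut_n\chi_g)=\kappa_g\hat u(n)+O(p^{-2+O(\delta)})$, and hence the third.
\end{proof}

\subsection{Petersson's formula}

\begin{lemma}\label{petersson}
There are functions $0\le\omega^\pm\ll p^\eps$ on $\calF$ with the following
properties. On $\calF^+$ we have $\omega^-=0$ and $\omega^+\gg p^{-\eps}$.
Outside $\calF^+$, the function $\omega^+$ is supported on the $O(p)$ forms of
level $p$. For $m,n\le p^3$ and $g\ne1$,
\begin{align}
\label{pet1}
\E(\omega^\pm\lambda_m\lambda_n)&=\delta_{mn}
+O\bigl(p^\eps\min\bigl((mn)^{1/2}p^{-2},(mn)^{1/4}p^{-3/2}\bigr)\bigr),\\
\label{pet2}
\E(\omega^-\lambda_m\lambda_n\chi_g)&\ll\delta_{mn}p^{-1}
+(mn)^{1/2}p^{-5/2+\eps}.
\end{align}
\end{lemma}

\begin{proof}
Identify $H^0(X,\Omega^1)^T$ with $S_2(\Gamma_0(p^2))$. An antidiagonal element
$w$ acts as $w_{p^2}$. The $\pm$-eigenspace in $\pi_f^T$ has dimension at most
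one. If it is spanned by $f^\pm$, with first coefficient $1$, put
$\omega^\pm(f)=g_Y/(2\pi(f^\pm,f^\pm))$. Otherwise put $\omega^\pm(f)=0$. The
bounds on these weights follow from those on $L(1,\mathrm{Sym}^2f)$.

Let $e_T$ be the average over $T$. For $g'\in G$ put
$$\Delta_{g'}=\frac1{4\pi\sqrt{mn}}\sum_F\overline{a_m(F)}\,a_n(e_Tg'F),$$
where $F$ runs over an orthonormal basis of $S_2(\Gamma_0(p^2))$. The left side
of \eqref{pet1} is $\Delta_1\pm\Delta_w$. The left side of \eqref{pet2} is the
mean of $\Delta_{g'}-\Delta_{g'w}$ over the class $\calC$ of $g$.

The operator $e_Tg'$ is the average of the slash operators attached to the
elements of $\SL_2(\F_p)$ in $Tg'T$. Suppose that their lower left entries are
non-zero. Petersson's formula for a pair of cusps \cite[Chapter~3]{Iw97} and
the Chinese remainder theorem give
$$\Delta_{g'}=-2\pi\sum_{p\nmid c}\sigma_c\,
\frac{S(m\bar p,n\bar p;c)}{pc}\,J_1\Bigl(\frac{4\pi\sqrt{mn}}{pc}\Bigr).$$
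Here $\sigma_c$ is the mean of $e^{2\pi i\bar c(mu+nu')/p}$ over the diagonals
$(u,u')$ of those elements whose lower left entry is $c$ modulo $p$. Weil's
bound, with $J_1(t)\ll\min(1,t)$, shows that $\Delta_{g'}$ is bounded by the
error term in \eqref{pet1}. The usual formula, with moduli divisible by $p^2$,
gives the same bound for $\Delta_1-\delta_{mn}$. This proves \eqref{pet1}.

If no entry of $g'$ is zero, the double coset is defined by $uu'=\kappa$ for
some $\kappa\ne0,1$. Then $(p-1)\sigma_c$ is a Kloosterman sum modulo $p$. So
$\sigma_c\ll p^{-1/2}$ and $\Delta_{g'}\ll(mn)^{1/2}p^{-5/2+\eps}$. If the
lower left entry is zero, then $e_Tg'$ is an average of translations, and
$|\Delta_{g'}|\le|\Delta_1|$. Only a proportion $O(1/p)$ of the elements of
$\calC$ or of $\calC w$ have a zero entry. This proves \eqref{pet2}.
\end{proof}

\begin{proposition}\label{complete}
Let $u$ be a function on $\calF^+$ with $\|u\|=1$. There is a function $z$ on
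$\calF$ such that $z(f)=pu(f)/d_f$ on $\calF^+$, $\|z\|\ll p^\eps$ and
$\Lambda(z)\ll p^{2+\delta/8+\eps}$. If $u$ satisfies \eqref{good}, one can
achieve $\Lambda(z)\ll p^{2-\delta+\eps}$.
\end{proposition}

\begin{proof}
Put $B=p^{1-\delta/8}$ for the first assertion and $B=p^{1+\delta}$ for the
second. For a real sequence $b$ supported on $m\le p^3$, write
$$\lambda_b=\sum b(m)\lambda_m,\qquad S_\sigma(b)=\sum|b(m)|m^\sigma,\qquad
Rb(n)=\E(\omega^-\lambda_b\lambda_n)-b(n).$$
By \eqref{pet1}, for $n\le p^3$,
\begin{align}
\label{R}
Rb(n)&\ll p^\eps\min\bigl(n^{1/2}S_{1/2}(b)p^{-2},\
n^{1/4}S_{1/4}(b)p^{-3/2}\bigr),\\
\label{norm}
\|\one\lambda_b\|^2+\|\omega^-\lambda_b\|^2&\ll p^\eps\Bigl(\sum b(m)^2+
\min\bigl(S_{1/2}(b)^2p^{-2},\ S_{1/4}(b)^2p^{-3/2}\bigr)\Bigr).
\end{align}
We shall take $z(f)=pu'(f)/d_f$ with $u'=u-\omega^-\lambda_b$. It suffices to
arrange that
\begin{equation}\label{goal}
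\|u'\|\ll p^\eps,\qquad \E(u'\lambda_n\chi_g)\ll p^\eps\sqrt n/B
\quad\text{for all $n$ and $g$.}
\end{equation}
For $n>p^3$ the second bound follows from the first.

Let $c(n)=\E(u\lambda_n)\ll n^\eps$. Put $b_0(n)=c(n)$ if $|c(n)|>\sqrt n/B$,
and $b_0(n)=0$ otherwise. Then $b_0$ is supported on $n\le p^3$. With
$\Theta=\sum b_0(n)^2$ we have
$$S_{1/2}(b_0)\le B\Theta,\qquad
\Theta=\E(u\lambda_{b_0})\le\|\one\lambda_{b_0}\|.$$

In the first case \eqref{norm} gives
$\Theta^2\ll p^\eps(\Theta+p^{-\delta/4}\Theta^2)$, so $\Theta\ll p^\eps$. Take
$b=b_0$. Then $\|u'\|\ll p^\eps$, and
$\E(u'\lambda_n)=c(n)-b_0(n)-Rb_0(n)\ll\sqrt n/B$ by \eqref{R}. For $g\ne1$,
the bound $\chi_g\ll1/p$ suffices.

In the second case, split the sum at $p^{9/8}$ and use \eqref{good}. This gives
$$S_{1/4}(b_0)\ll p^{11/16+O(\delta)}+p^{-9/32}B\Theta\ll p^{0.72}(1+\Theta).$$
Since $2\cdot0.72<3/2$, estimate \eqref{norm} again gives $\Theta\ll p^\eps$.
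Put $b_1(n)=-Rb_0(n)$ for $n\le p^{0.9}$, and $b_1(n)=0$ otherwise. By
\eqref{R},
$$b_1(n)\ll\sqrt n\,p^{-1+\delta+\eps},\qquad
S_{1/2}(b_1)\ll p^{0.8+\delta+\eps},\qquad \sum b_1(n)^2\ll1 .$$
Take $b=b_0+b_1$. Applying \eqref{norm} to each summand gives
$\|u'\|\ll p^\eps$. Next,
$$\E(u'\lambda_n)=(c-b_0)(n)-(Rb_0+b_1)(n)-Rb_1(n).$$
The middle term vanishes for $n\le p^{0.9}$. For larger $n$ it is
$\ll n^{1/4}p^{-0.78+\eps}\le\sqrt n\,p^{-1.005+\eps}$. The last term is
$\ll\sqrt n\,p^{-1.2+\delta+\eps}$. This proves \eqref{goal} for $g=1$.

For $g\ne1$, estimate \eqref{pet2} gives
$$\E(u'\lambda_n\chi_g)\ll|\E(u\lambda_n\chi_g)|+\frac{|c(n)|+|b_1(n)|}p
+\sqrt n\,p^{-3/2+\delta+\eps}.$$
The terms $|\E(u\lambda_n\chi_g)|$ and $|c(n)|/p$ are acceptable for
$n\le n_0$ by \eqref{good}. For $n>n_0$ they are
$\ll p^{-1+\eps}\le p^\eps\sqrt n/B$. The other terms are smaller.
\end{proof}

\subsection{Proof of Theorem~\ref{flat}}

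By \eqref{types} and \eqref{l1} we have $\sup|\gamma_{PP}^\flat|\ll p^\eps$,
and $\sup|\gamma_{PQ}^\flat|\ll rp^{-1/2+\eps}$ if $P\ne Q$. Write
$\gamma=\gamma_{PQ}$, which we may assume non-zero.

If $r>p^{\delta/2}$, apply Proposition~\ref{complete} to
$u=\gamma/\|\gamma\|$. Theorem~\ref{vojta}, applied to $p^{-\eps}z$, gives
$\|\gamma\|\le2\E(z\gamma)\ll p^{-\delta/8+\eps}$.

Now let $r\le p^{\delta/2}$, which includes the case $P=Q$. It suffices to
bound $\|\gamma^\sharp\|$, and we may assume
$\|\gamma^\sharp\|\ge p^{-\delta}$. By Corollary~\ref{sharp},
$u=\gamma^\sharp/\|\gamma^\sharp\|$ satisfies \eqref{good}. In particular
$\E(u\gamma^\flat)\ll p^{-1+O(\delta)}$. Take $z$ from the second part of
Proposition~\ref{complete}. Since $p/d_f=1+O(1/p)$, we have
$\E(z\gamma)\ge\frac12\|\gamma^\sharp\|-p^{-1+O(\delta)}$, and
Theorem~\ref{vojta} concludes.\qed

\section{Forms of rank one}\label{End}

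Let $S$ be the set of $f\in\calF^+$ with $L'(f,1)\ne0$. By Gross--Zagier
\cite{GZ} and Kolyvagin--Logachev \cite{KL}, the abelian variety attached to
such an $f$ has rank over $\Q$ equal to its dimension. So the $f$-component of
$\mathrm{Jac}(Y)(\Q)\otimes\R$ is a line. We need to know that a short
combination of Hecke eigenvalues cannot be small on $S$.

\begin{lemma}\label{moment}
Let $\Pi=\sum_{n\le n_0^2}c_n\lambda_n$, with real $c_n\ll p^{O(\delta)}$.
Assume that $|\Pi|\ll p^\eps$ on $\calF^+$. Then
$$\sum c_n^2\ll p^\eps\|\Pi\one_S\|+p^{-1/2+O(\delta)},$$
where $\one_S$ is the indicator of $S$.
\end{lemma}

\begin{proof}
On $\calF^+$, the value $L'(f,1)$ is given by the function
$$\mathcal L=2\sum_m\frac{\lambda_m}{\sqrt m}E_1\Bigl(\frac{2\pi m}p\Bigr),
\qquad E_1(t)=\int_t^\infty e^{-s}\frac{ds}s .$$
By \eqref{pet1}, $\E(\omega^+\mathcal L^2)\ll p^\eps$. Hence
$I:=\E(\one\omega^+\mathcal L\Pi^2)\ll p^\eps\|\Pi\one_S\|$.

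Use \eqref{pet1} again, and discard the forms of level $p$ by the trivial bound
$\mathcal L\ll p^{1/2+\eps}$. For $n\le n_0^4$ and an absolute constant $c'$ we
get
$$\E(\one\omega^+\mathcal L\lambda_n)
=\frac{2(\log(p/n)+c')}{\sqrt n}+O(p^{-1/2+O(\delta)}).$$
Put $v_n=\sum_mc_{nm}/\sqrt m$, and let $\Lambda_0$ be von Mangoldt's function.
The relation $\lambda_m\lambda_n=\sum_{k\mid(m,n)}\lambda_{mn/k^2}$ gives
$$\frac I2=(\log p+c')\sum_nv_n^2
-2\sum_{n,m}\frac{\Lambda_0(m)}{\sqrt m}v_nv_{nm}+O(p^{-1/2+O(\delta)}).$$
Since $2|v_nv_{nm}|/\sqrt m\le v_n^2/m+v_{nm}^2$, the second term is at most
$(2\log n_0+O(1))\sum v_n^2$ in absolute value. Therefore
$\sum v_n^2\le I+O(p^{-1/2+O(\delta)})$. M\"obius inversion and Cauchy's
inequality give $\sum c_n^2\ll p^\eps\sum v_n^2$.
\end{proof}

\paragraph{Proof of Theorem~\ref{MTd}}
Suppose that $Q$ is not isogenous to any conjugate of $P$. Let $\Gamma_{PQ}$ be
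the sum of $\gamma_{P'Q'}$ over all conjugates $P'$ of $P$ and $Q'$ of $Q$.
Define $\Gamma_{PP}$ and $\Gamma_{QQ}$ likewise. Up to scaling, these are the
pairings between the $f$-components of the traces of $P$ and $Q$. Those traces
are rational. So $\Gamma_{PP}\Gamma_{QQ}=\Gamma_{PQ}^2$ on $S$, and hence
$$0\le\min(\Gamma_{PP},\Gamma_{QQ})\le|\Gamma_{PQ}|\quad\text{on }S .$$
Apply Theorem~\ref{flat} to all pairs of conjugates. It shows that
$\Gamma_{PQ}$, $\Gamma_{PP}-(\deg P)\gamma_{PP}^\flat$ and
$\Gamma_{QQ}-(\deg Q)\gamma_{QQ}^\flat$ have norm $O(p^{-\delta/9})$. Since
$\gamma^\flat_{PP}$ and $\gamma^\flat_{QQ}$ are $O(p^\eps)$, their product
$\Pi$ satisfies $\|\Pi\one_S\|\ll p^{-\delta/9+\eps}$. Expand $\Pi$ on
$\calF^+$ by the Hecke relations as $\sum_{n\le n_0^2}c_n\lambda_n$. By
Lemma~\ref{moment},
\begin{equation}\label{small}
\sum c_n^2\ll p^{-\delta/9+\eps}.
\end{equation}

Now compute the coefficient of $t_1$ in this formal expansion in two ways:
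$$\sum_m\frac{c_{m^2}}m=\sum_{n\le n_0}
\frac{\hat\gamma_{PP}(n)\,\hat\gamma_{QQ}(n)}{\psi(n)} .$$
The term $n=1$ is $|P|^2|Q|^2/H^2\gg(\log p)^{-2}$ by
Proposition~\ref{compare}. For $n>1$, both factors are at most
$p^{-2+O(\delta)}$ by \eqref{types}, and at least $-p^{O(\delta)}$ by
\eqref{l1}. So the sum of these terms is at least $-p^{-2+O(\delta)}$. Cauchy's
inequality gives $\sum c_n^2\gg(\log p)^{-4}$, which contradicts \eqref{small}
for large $p$.\qed

\paragraph{Proof of Theorem~\ref{MT} and Corollary~\ref{serre}}
First, a rational point of $Y$ is determined by its $j$-invariant. Indeed, for
any $E/\Q$ the image of inertia at $p$ in $G$ contains an element of order
$\gg p$ \cite[\S8.4]{Se81}. A rational point above $j(E)$ is represented by at
most three Cartan subgroups, which Galois permutes. So the sixth power of this
element normalizes each of them. But an element of order greater than $2$
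normalizes at most one non-split Cartan subgroup.

Let $P,Q$ be non-trivial rational points. They are isogenous by
Theorem~\ref{MTd}. If $j(P)\ne j(Q)$, the cyclic isogeny between their curves
has a non-trivial Galois-stable kernel, since these curves have no CM. By a
theorem of Lemos~\cite{Le19}, a non-CM curve over $\Q$ with a non-trivial
rational cyclic isogeny has surjective $\rho_{E,p}$ for all $p>37$. This is a
contradiction, so $P=Q$.

There are $13$ rational CM invariants and $Y$ has no rational cusp, so
$\#Y(\Q)\le14$. Finally, for $p>37$, a non-CM curve over $\Q$ with
non-surjective $\rho_{E,p}$ gives a point of $Y(\Q)$, by
\cite{Ma78,Se81,BPR}.\qed

\begin{remark}
We have not computed $p_0$. For $p\equiv3\bmod4$ the set $\calF$ contains CM
forms, and for these the lower bound on $L(1,\mathrm{Sym}^2f)$ rests on
Siegel's theorem. So $p_0$ is ineffective as the proof stands. To remove the
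last exception one would like to take a CM point for $Q$. But \eqref{main} then
gives nothing, because the lower bound \eqref{isog} fails for such a point.
\end{remark}

\end{document}
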